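# Polynomial equivalence in characteristic zero: Arthur–Merlin protocols over ℂ and a search bound over ℚ

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove unconditionally that polynomial equivalence, tensor isomorphism and algebra isomorphism over ℂ lie in AM ∩ coAM. They are therefore not NP-hard unless the polynomial hierarchy collapses. Over ℚ, we prove that equivalent inputs admit an equivalence of singly exponential bit size, and that exponential size is necessary. This places the rational problems in NEXP, and in NP for every fixed number of variables.

## 1. Introduction

Let $n\ge2$ and $d\ge1$. Let $V$ be a finite direct sum of the following representations of $\mathrm{GL}_n$: polynomials of degree at most $d$ in $n$ variables, and mixed tensors of order at most $d$. For a field $F$, consider:

> $\mathrm{EQ}(F)$: given $f,f'\in V(\mathbb Z)$ as full lists of coordinates, is $f'=g\cdot f$ for some $g\in \mathrm{GL}_n(F)$?

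This includes equivalence of polynomials and of tuples of polynomials, and isomorphism of algebras. It includes tensor isomorphism [GQ], by appending the projections onto the factor spaces. Rational inputs reduce to integral ones by scaling.

### Previous results

Over finite fields, polynomial equivalence is in NP ∩ coAM [Th, Sax]. Murthy, Nair and Saha [MNS] relate equivalence testing for two particular families, the determinant and the trace of a matrix product. They begin by recording two gaps in the general theory. Over fields such as ℂ, the best bound comes from solving arbitrary polynomial systems, which could be a harder problem. Over ℚ, they list even decidability as open.

**Over ℂ**, the best bounds have remained those for Hilbert's Nullstellensatz: AM under the Generalized Riemann Hypothesis [Ko], and the counting hierarchy unconditionally [AGS]. See [Hu, §1.2] for a recent account. I know of no coAM bound, even under GRH.

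**Over ℚ**, bare decidability can in fact be extracted from Sarkisyan's algorithm for comparing Galois cocycles [Sar], together with the Hasse principle. I know of no general complexity bound, or bound on the size of an equivalence. Polynomial search bounds are known for quadratic forms, even over ℤ [LM]. There are also polynomial diameter bounds for certain adelic homogeneous spaces of fixed dimension [MST].

### New results

**Theorem 1.** $\mathrm{EQ}(\mathbb C)\in\mathrm{AM}\cap\mathrm{coAM}$, unconditionally.

By [BHZ], $\mathrm{EQ}(\mathbb C)$ is not NP-hard unless the polynomial hierarchy collapses. Solvability of polynomial systems is NP-hard. So, barring a collapse, equivalence is strictly easier than solvability.

**Theorem 2.** There is an absolute constant $c$ with the following property. Suppose $f,f'\in V(\mathbb Z)$ have coordinates of absolute value at most $B\ge 2$ and are $\mathrm{GL}_n(\mathbb Q)$-equivalent. Then some rational equivalence has all numerators and denominators at most
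$$B^{(2d)^{n^c}}.$$

Guessing this matrix shows that $\mathrm{EQ}(\mathbb Q)\in\mathrm{NEXP}$, and that $\mathrm{EQ}(\mathbb Q)\in\mathrm{NP}$ for each fixed $n$. The exponential dependence on $n$ is unavoidable.

**Theorem 3.** For $n\ge5$ and integers $k\ge2$, there are rationally equivalent cubic forms in $n$ variables, with coefficients in $\{0,1,k^3\}$, such that every rational equivalence has an entry of bit size $\Omega(2^n n^{-2}\log k)$.

### Methods

An equivalence modulo $p$ may require an extension field of exponential degree, so it cannot serve as a certificate. Our certificate is instead a curve of polynomial degree over $\mathbb F_p$ that joins $f$ to $f'$ and is tangent to the orbits. We find it on a Frobenius-stable component of a moduli space of covers. The use of a canonical component follows Kollár–Szabó [KS]. The use of Nielsen moves is related to Dunfield–Thurston [DT], and the point count follows the method of [EVW].

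For Theorem 2 we construct small local equivalences, make them compatible using class field theory, and pass to a rational point using a spectral gap. The last step is in the spirit of [LM, MST].

## 2. Heights

The letter $E$ denotes any quantity bounded by $(2d)^{n^{O(1)}}$. All implied constants are absolute. A nonnegative real number is **small** if it is at most $E\log B$. A tuple of at most $E$ algebraic numbers is small if it generates a field of degree at most $E$ and its entries have small logarithmic Weil height.

Linear algebra in $n^{O(1)}$ unknowns preserves smallness, by Cramer's rule. The field generated by a small tuple has small log-discriminant. The primes above which a small tuple fails to be integral have small $\sum\log p$.

For a place $v$ of ℚ and $g\in\mathrm{GL}_n(\overline{\mathbb Q}_v)$, put
$$\ell_v(g)=\log\max(\|g\|_v,\|g^{-1}\|_v).$$
We use operator norms, for the Euclidean norm at infinity and the sup norm elsewhere. Then $\ell_v$ is nonnegative and subadditive. An adelic matrix is small if $\ell(g)=\sum_v\ell_v(g_v)$ is small. For rational matrices the two notions agree.

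Embed $\mathrm{GL}_n$ in affine $2n^2$-space by $g\mapsto(g,g^{-1})$. Let $Z$ be a closed subset of this affine space, defined by integer polynomials of degree at most $E$ and small height. We use three standard facts.

- **(H1)** Every geometric irreducible component of $Z$ contains a small algebraic point.
- **(H2)** If $Z(\mathbb C)=\emptyset$, the ideal generated over ℤ by the equations contains a nonzero integer of small height [KPS].
- **(H3)** Every connected component of $Z(\mathbb R)$ meets a ball about the origin whose radius has small logarithm [BR].

Fact (H1) follows from the arithmetic Bézout inequality [KPS]. A nonconstant coordinate on an irreducible variety of degree $D$ omits at most $D$ values, as one sees on a generic curve section. So we can cut down to a point by setting successive coordinates equal to integers in $[0,E]$.

## 3. Proof of Theorem 1

Put
$$m=(2d)^{2n^2}n!,\qquad \gamma=2\lceil(2n+1)\log_2m\rceil,\qquad e=d(n+1)(2\gamma+1),$$
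$$p_0=2^{30\gamma^2}+(5e)^{2n^2+3}.$$
The numbers $\gamma$, $e$ and $\log p_0$ are polynomial in $n,d$. Throughout this section $k=\mathbb F_p$ with $p>p_0$, and $\mathrm{Fr}$ is Frobenius.

Let $f\in V(k)$. Write $O_f$ for its orbit under $\mathrm{GL}_n(\bar k)$, and $H$ for its reduced stabilizer. By Bézout, $\pi=H/H^\circ$ has order at most $(2d)^{2n^2}$.

### 3.1 A finite subgroup

The first assertion below is a quantitative form of a lemma of Borel and Serre; compare [LA].

**Lemma 4.** There is a finite étale $k$-subgroup $\Phi\subset H$, of order prime to $p$ and at most $2^{\gamma/2}$, that meets every component of $H$. For each $f'\in O_f(k)$ there is a Frobenius-stable coset $Y_{f'}=\Phi g\subset\mathrm{GL}_n(\bar k)$ with $g^{-1}\cdot f=f'$.

*Proof.* Let $T$ be a maximal $k$-torus of $H^\circ$, and let $N$ be its normalizer in $H$. Then $N$ surjects onto $\pi$, and $N^\circ=T\times U$ with $U$ unipotent. The Weyl group of $H^\circ$ faithfully permutes the weights of $T$. Hence $W=N/N^\circ$ has order $w\le m<p$.

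The maps $T\to T/T[w]\to T/T[w^2]$ both identify with multiplication by $w$. They therefore kill positive-degree cohomology of $W$. The abelian quotients in the derived series of $U$ are $p$-groups and have no such cohomology. It follows that $N/T[w]\to W$ splits over $\bar k$, and that any two splittings become $N^\circ$-conjugate in $N/T[w^2]$.

Let $\Phi_1\subset N(\bar k)$ be the preimage of the resulting complement in $N/T[w^2]$. Its order divides $w^{2n+1}$, and $\mathrm{Fr}(\Phi_1)=a\Phi_1a^{-1}$ for some $a\in N^\circ$. By Lang's theorem, $a=\mathrm{Fr}(c)^{-1}c$ with $c\in N^\circ$. Take $\Phi=c\Phi_1c^{-1}$.

Next choose $g_0$ with $g_0^{-1}\cdot f=f'$. Write $\mathrm{Fr}(g_0)=h\phi g_0$ with $h\in H^\circ$ and $\phi\in\Phi$. Lang's theorem for $\phi^{-1}\mathrm{Fr}(\cdot)\phi$ gives $c'\in H^\circ$ with $\mathrm{Fr}(c')h\phi=\phi c'$. Then $g=c'g_0$ satisfies $\mathrm{Fr}(g)=\phi g$. ∎

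We regard $Y_{f'}$ as a right $\Phi$-torsor over $k$, with $\phi$ acting by $g\mapsto\phi^{-1}g$.

### 3.2 Covers of curves of logarithmic genus

**Lemma 5.** Let $\Phi$ be a finite étale $k$-group of order $N\le2^{\gamma/2}$, prime to $p$. Some smooth projective geometrically connected $k$-curve $C$ of genus $\gamma$ carries a geometrically connected $\Phi$-torsor $\widetilde C\to C$.

*Proof.* Let $\mathcal S$ be the $k$-stack classifying a stable one-pointed curve of genus $\gamma$, an étale $\Phi$-torsor on it, and a lift of the marked point. This is a Deligne–Mumford stack [ACV]. Étale torsors lift uniquely along nilpotent thickenings, so $\mathcal S\to\overline{\mathcal M}_{\gamma,1}$ is étale. In particular, $\mathcal S$ is smooth.

*A Frobenius-stable component.* Let $h=(h_1,\dots,h_\gamma)$ generate $\Phi(\bar k)$. Take a stable curve of genus zero with marked points $P,a_1,b_1,\dots,a_\gamma,b_\gamma$. Glue $a_i$ to $b_i$, and glue the trivial torsor there by left multiplication by $h_i$. The resulting torsor is connected. This construction defines a morphism
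$$\overline{\mathcal M}_{0,2\gamma+1,\bar k}\longrightarrow\mathcal S_{\bar k}.$$
Its source is connected, so its image lies in one connected component $\mathcal S(h)$.

We claim that $\mathcal S(h)$ is independent of $h$. Relabelling the points shows that it is unchanged by permuting or inverting entries.

Now take a genus-zero curve with two components meeting at a node $o$, where the second component carries only $b_1,b_2$. After gluing, the components meet in three nodes, with labels $1,h_1,h_2$. Changing the trivialization on the second component turns these labels into $h_1^{-1},1,h_1^{-1}h_2$. Cutting the first and third nodes, instead of the second and third, shows that
$$\mathcal S(h_1,h_2,h_3,\dots)=\mathcal S(h_1^{-1},h_1^{-1}h_2,h_3,\dots).$$
Thus $\mathcal S(h)$ is invariant under all Nielsen moves.

Every generating tuple contains a generating subtuple of length at most $\log_2N\le\gamma/2$. Given generating tuples $h,h'$, permute them so that the first half of $h$ and the second half of $h'$ generate. Use the first half of $h$ to turn its second half into that of $h'$. Then use this second half to correct the first. This proves the claim.

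Frobenius sends $\mathcal S(h)$ to $\mathcal S(\mathrm{Fr}\,h)$, so this component is defined over $k$. It is geometrically irreducible because it is smooth. Let $\mathcal S^\circ$ be its nonempty open part over $\mathcal M_{\gamma,1}$. All its torsors are geometrically connected, since the number of geometric connected components is locally constant in a proper flat family with geometrically reduced fibres.

*A rational point.* For the constant group $\Phi(\bar k)$, the same moduli problem for smooth curves is finite étale over $\mathcal M_{\gamma,1}\otimes\mathbb Z[1/N]$, of degree at most $N^{2\gamma}$. It is tamely ramified along the normal-crossings boundary of $\overline{\mathcal M}_{\gamma,1}$ [DM, ACV]. By the specialization theorem for tame covers, its fibres in characteristics $p$ and $0$ have the same Betti numbers.

The orbifold $\mathcal M_{\gamma,1}(\mathbb C)$ has a cell decomposition indexed by one-face ribbon graphs with at most $6\gamma-3$ edges [Ha]. There are at most $(12\gamma)^{6\gamma}$ such graphs. The sum of the compactly supported Betti numbers of $\mathcal S^\circ_{\bar k}$ is therefore at most
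$$N^{2\gamma}(12\gamma)^{6\gamma}\le2^{15\gamma^2}.$$
By the trace formula [Be] and Deligne's bounds, the weighted number of $k$-points of $\mathcal S^\circ$ is at least
$$p^{3\gamma-2}\bigl(1-2^{15\gamma^2}p^{-1/2}\bigr)>0.\qquad ∎$$

### 3.3 The certificate

For a field $K\supset k$ and $u\in V(K)$, let $r(u)=\dim_K(\mathfrak{gl}_n(K)\cdot u)$.

A **certificate** for $(f,f')$ consists of an irreducible $Q\in k[t,z]$, monic in $z$, and a vector $a\in V(k[t,z])$. All total degrees must be at most $3e$. Put $K=k(t)[z]/(Q)$ and $u=a/Q_z$, where $Q_z=\partial Q/\partial z$. We require:

1. $Q=0$ and $Q_z\ne0$ at $(0,0)$ and $(1,0)$, with $u(0,0)=f$ and $u(1,0)=f'$.
2. $du/dt\in\mathfrak{gl}_n(K)\cdot u$.
3. $r(u)=r(f)=r(f')$.

A certificate has polynomial size. It can be checked in deterministic polynomial time, by irreducibility testing [Ka] and linear algebra over $k(t)$.

**Proposition 6.** Elements $f,f'\in V(k)$ are $\mathrm{GL}_n(\bar k)$-equivalent if and only if they have a certificate.

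*Proof of soundness.* The curve $C'=\{Q=0,\ Q_z\neq0\}$ is smooth and irreducible. It has a rational point, so it is geometrically irreducible. Consider
$$\psi:\mathrm{GL}_n\times C'\to V,\qquad(g,P)\mapsto g\cdot u(P).$$
By condition 2, the generic rank of $d\psi$ is $r=r(u)$.

We check that the image has dimension $r$. Use the $2n^2+3$ coordinates $g,g^{-1},t,z,1/Q_z$ on the source. Its equations and the coordinates of $\psi$ have degree at most $5e$. Take a maximal algebraically independent set of coordinates of $\psi$, and complete it to a transcendence basis using source coordinates. By Bézout, the function field has degree at most $(5e)^{2n^2+3}<p$ over the subfield they generate. The extension is therefore separable, and the chosen functions have independent differentials. So the image has dimension $r$.

The closure of the image is irreducible and contains $O_f$ and $O_{f'}$. By condition 3, both orbits have dimension at least $r$. Both are thus dense and open in this closure, and they coincide.

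*Proof of completeness.* Let $f'\in O_f(k)$. Take $\Phi$ from Lemma 4, put $N=|\Phi|$, and take $\widetilde C\to C$ from Lemma 5.

For any $\Phi$-torsor $Y$ over $k$, the twist $\mathrm{Isom}_\Phi(Y,\widetilde C)$ is a geometrically connected curve of genus at most $N\gamma$. By Weil's bound it has at least $p+1-2N\gamma\sqrt p>2N$ rational points. So at least three rational fibres of $\widetilde C\to C$ are isomorphic to $Y$. Choose distinct $P_0,P_1,P_2\in C(k)$ such that the fibres at $P_0,P_1$ are $Y_f,Y_{f'}$.

Let $\mathcal E=\widetilde C\times^\Phi k^n$. This vector bundle becomes trivial on $\widetilde C$ and so has degree zero. Its sections are the functions $s$ on $\widetilde C$ with $s(P\phi)=\phi^{-1}s(P)$. The identifications of the fibres with $Y_f,Y_{f'}\subset\mathrm{GL}_n$ give $k$-bases of $\mathcal E_{P_0}$ and $\mathcal E_{P_1}$.

Put $Z_0=(2\gamma+1)P_2$. Then $H^1(\mathcal E(Z_0-P_0-P_1))=0$, because the Serre dual bundle pulls back to a sum of line bundles of negative degree. Hence the two bases extend simultaneously to $n$ sections of $\mathcal E(Z_0)$. These form a matrix $M$ of rational functions on $\widetilde C$.

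The vector $u=M^{-1}\cdot f$ is $\Phi$-invariant, so it lies in $V(k(C))$. It satisfies $u(P_0)=f$ and $u(P_1)=f'$. Let $Z_1$ be the zero divisor of $\det M$ as a section of $(\det\mathcal E)(nZ_0)$. It has degree $n(2\gamma+1)$. The poles of $M$ and $M^{-1}$ are bounded by the pullbacks of $Z_0$ and $Z_1$. Thus all coordinates of $u$ lie in the Riemann–Roch space $L(Z)$, where
$$Z=d(Z_0+Z_1),\qquad\deg Z=e\ge2\gamma+4.$$
The support of $Z$ avoids $P_0$ and $P_1$.

It remains to choose a plane model. By Riemann–Roch there is $t\in L(Z)$ with pole divisor exactly $Z$, such that $t-i$ is a uniformizer at $P_i$ for $i=0,1$. Indeed, after prescribing the two first-order jets, we need only avoid at most $e<p$ proper affine subspaces. Since $\deg(3Z)-2e\ge2\gamma-1$, there is also $z\in L(3Z)$ that vanishes at $P_0,P_1$ and at no other point of $t^{-1}\{0,1\}$.

Let $Q(t,X)$ be the characteristic polynomial of $z$ over $k(t)$. The coefficient of $X^{e-j}$ is a polynomial in $t$ of degree at most $3j$. Both $Q(0,X)$ and $Q(1,X)$ have a simple root at zero. As $Q$ is a power of the minimal polynomial of $z$, it is irreducible, and $k(C)=k(t,z)$. Define
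$$a(t,X)=\mathrm{Tr}_{k(C)/k(t)}\left(u\,\frac{Q(t,X)}{X-z}\right).$$
This is a polynomial vector of total degree at most $3e$. Lagrange interpolation gives $a(t,z)=uQ_z(t,z)$, so condition 1 holds.

Over $k(\widetilde C)$ we have $du/dt=(-M^{-1}\,dM/dt)\cdot u$. Solvability of linear equations descends to $k(C)$, which gives condition 2. Condition 3 holds because $u,f,f'$ are equivalent over an extension field. ∎

### 3.4 The protocols

The separability argument above, applied to $g\mapsto g\cdot f$, also gives $\dim O_f=r(f)$.

By Lang's theorem, the $\mathrm{GL}_n(k)$-orbits in $O_f(k)$ correspond to the Frobenius-twisted conjugacy classes $c$ of $\pi$. Write $H_c$ and $\pi_c$ for the corresponding twists. Then
$$|O_f(k)|=\sum_c\frac{|\mathrm{GL}_n(k)|}{|H_c^\circ(k)|\,|\pi_c(k)|},\qquad\sum_c\frac1{|\pi_c(k)|}=1.$$
The second identity is the class equation. A connected linear $k$-group of dimension $j$ has between $(p-1)^j$ and $(p+1)^j$ points. Consequently
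$$0.9\,p^{r(f)}\le|O_f(k)|\le1.1\,p^{r(f)}.\tag{1}$$

Now let $f,f'\in V(\mathbb Z)$. For all but $E\log B$ primes $p$, they are equivalent over $\overline{\mathbb F}_p$ exactly when they are equivalent over ℂ. In the equivalent case, reduce the point given by (H1). In the other case, use (H2). Arthur picks a random prime $p>p_0$ with polynomially many bits. With enough bits, it is exceptional with probability at most $1/100$.

*Equivalence.* Merlin sends a certificate, and Proposition 6 applies.

*Non-equivalence.* If $r(f)\ne r(f')$ modulo $p$, Arthur accepts. Otherwise let $r$ be the common value and put $\Omega=O_f(k)\cup O_{f'}(k)$. By (1),
$$|\Omega|\le1.1\,p^r\ \text{ if }O_f=O_{f'},\qquad|\Omega|\ge1.8\,p^r\ \text{ otherwise}.$$
By Proposition 6, membership in $\Omega$ has efficiently checkable certificates. The Goldwasser–Sipser set lower bound protocol [GS] therefore lets Merlin prove that the second case holds. This proves Theorem 1. ∎

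## 4. Proof of Theorem 2

Notation introduced in Section 3 is not retained. We write $\mathbb A$ for the adeles of ℚ. Standard facts on algebraic groups over local and global fields are in [PR].

### 4.1 Reduction to a connected reductive group

Let $\widehat X=\{g:g\cdot f=f'\}=\hat x_0\widehat H$, where $\hat x_0$ is rational and $\widehat H$ is the stabilizer of $f$. The Lie algebra $\{Y:Y\cdot f=0\}$ has a small basis. So does the Lie algebra $\mathfrak u$ of the unipotent radical $U$, since $\mathfrak u$ is the radical of the trace form $\mathrm{tr}(YY')$.

The flag $\mathbb Q^n\supset\mathfrak u\mathbb Q^n\supset\mathfrak u^2\mathbb Q^n\supset\cdots$ is therefore small. Every element of $\widehat X$ carries it to the corresponding flag for $f'$. After small changes of basis, both flags are the same standard flag.

Let $\mathrm{gr}$ denote passage to the block diagonal part. Its kernel on $\widehat H$ is $U$. Put
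$$H=\mathrm{gr}(\widehat H^\circ),\qquad x_0=\mathrm{gr}(\hat x_0),\qquad X=x_0H.$$
These have the following properties.

- **(P1)** $H$ is connected and reductive, and $\mathfrak h=\mathrm{Lie}\,H$ has a small basis.
- **(P2)** $X$ contains a small algebraic point $y$, by (H1).
- **(P3)** $x_0H(\mathbb R)^\circ$ contains a point with small $\ell_\infty$, by (H3).
- **(P4)** After diagonalizing a maximal torus of $H$, its cocharacter lattice $\Lambda\subset\mathbb Z^n$ is defined by integer equations $\langle\mu,\cdot\rangle=0$ with $\|\mu\|_1\le d$. In particular, $\Lambda$ has a basis with entries bounded by $E$.

For (P4), lift the torus to a maximal torus of $\widehat H$, which has the same weights. In an eigenbasis, the lift is the identity component of the group of diagonal matrices fixing $f$. The vectors $\mu$ are the weights of the nonzero coordinates of $f$.

It suffices to find a small $x\in X(\mathbb Q)$. To see this, note that
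$$x^{-1}\{g\in\widehat X:\mathrm{gr}(g)=x\}$$
is a coset of $U$ in the upper unitriangular group, defined over ℚ. Order the entries above the diagonal by their distance from it. Let $N_j$ be the unitriangular subgroup on which the first $j$ entries vanish. Let $I$ be the set of $j$ with $U\cap N_{j-1}\ne U\cap N_j$.

Right multiplication by an element of $N_{j-1}$ fixes the earlier entries and translates entry $j$. Successive elimination shows that each coset of $U$ has exactly one point whose entries in $I$ vanish. In our coset this point is rational by uniqueness, and small by (H1). It gives a small point of $\widehat X(\mathbb Q)$.

### 4.2 Splitting data and good primes

The centralizer of a small regular element of $\mathfrak h$ is the Lie algebra of a maximal ℚ-torus $T$. Choose a small element of $\mathrm{Lie}\,T$ that separates the distinct weights on $\overline{\mathbb Q}^n$ and on $\mathfrak{gl}_n$. Both choices only require avoiding a hypersurface of degree $n^{O(1)}$.

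Let $L$ be the splitting field of the characteristic polynomial of the second element. Put $\Gamma=\mathrm{Gal}(L/\mathbb Q)$ and $m=|\Gamma|\le n!$. Then $\log|\mathrm{disc}\,L|$ is small, and a small $b\in\mathrm{GL}_n(L)$ makes $T_0=b^{-1}Tb$ diagonal.

Let $\rho:G\to H$ be the simply connected cover of the derived group. Its kernel has order $m_0\le2^n$. Identify $\mathrm{Lie}\,G$ with $\mathfrak g=[\mathfrak h,\mathfrak h]$. Fix the following small data:

- a basis $(Y_i)$ of $\mathfrak g$ consisting of integer matrices;
- a Chevalley basis of $\mathfrak g_L$ with root vectors $e_\alpha$, obtained from small simple root vectors by iterated brackets of length at most $n^2$;
- the determinant $\delta$ of the Chevalley basis relative to $(Y_i)$;
- the trace-orthogonal projection $\Pi:\mathfrak{gl}_n\to\mathfrak h$.

Let $r_v$ be the maximum, over all embeddings into $\overline{\mathbb Q}_v$, of
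$$\ell_v(y),\quad\ell_v(b),\quad\log\|e_\alpha\|_v,\quad\log\|\Pi\|_v,\quad\bigl|\log|\delta|_v\bigr|.$$
Then $\sum_vr_v$ is small. Let $S$ consist of the primes that are at most $n$, ramify in $L$, or have $r_p>0$. The sum $\sum_{p\in S}\log p$ is small.

For each $\sigma\in\Gamma$, choose a prime $p_\sigma\notin S$ with Frobenius conjugate to $\sigma$ and with $\log p_\sigma$ small. This is possible because the least unramified prime with a given Frobenius class is bounded by a fixed power of the discriminant [LMO]. Apply that theorem to $L\bigl(\sqrt{-\prod_{p\in S}p}\bigr)$, in which every prime of $S$ ramifies. Put $S'=S\cup\{p_\sigma:\sigma\in\Gamma\}$.

**Lemma 7.** For $p\notin S$, the closure of $H$ in $\mathrm{GL}_{n,\mathbb Z_p}$ is reductive with connected fibres, and $X(\mathbb Q_p)$ meets $\mathrm{GL}_n(\mathbb Z_p)$.

*Proof.* Let $\mathcal O$ be the ring of integers of a finite extension of $\mathbb Q_p$ containing $L$ and the entries of $y$. Let $\mathcal H$ be the split reductive $\mathcal O$-model determined by $T$ and the $e_\alpha$.

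The inclusion $H\subset\mathrm{GL}_n$ extends to the big cell of $\mathcal H$, because $b^{\pm1}$ and $\exp(te_\alpha)$ are integral. The complement of the big cell and the generic fibre has codimension at least two. So the inclusion extends to a homomorphism $\mathcal H\to\mathrm{GL}_{n,\mathcal O}$.

In odd residue characteristic, a homomorphism from a reductive group scheme that is a closed immersion generically is a closed immersion [PY, Cor. 1.3]. Closure commutes with flat base change, which proves the first assertion. The closure of $X$ becomes $y\mathcal H$ over $\mathcal O$, so it is a torsor. It has a $\mathbb Z_p$-point by Lang's theorem and Hensel's lemma. ∎

### 4.3 Small points at every prime

In this subsection norms are $p$-adic, and $\ell$ means $\ell_p$.

**Lemma 8.** Let $H'\subset\mathrm{GL}_n$ be a $\mathbb Q_p$-subgroup. Let $\Pi'$ be a $\mathbb Q_p$-linear projection onto its Lie algebra, of norm at most $P\ge1$. Suppose $\Delta\in\mathrm{GL}_n(\mathbb Q_p)$ and $t\in H'(\overline{\mathbb Q}_p)$ satisfy
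$$\|t^{-1}\Delta-1\|\le\varepsilon\le p^{-4}P^{-3}.$$
Then some $g\in H'(\mathbb Q_p)$ satisfies $\|g^{-1}\Delta-1\|\le P\varepsilon$.

*Proof.* Work in a finite Galois extension over which $t$ is defined. Put
$$\Psi(Z)=\exp(\Pi'Z)(1+Z-\Pi'Z).$$
On the ball $\|Z\|\le p^{-4}P^{-2}$, the map $\Psi(Z)-1-Z$ has Lipschitz constant at most $p^{-2}$. Hence $\Psi$ is an isometric bijection from this ball onto the ball of the same radius about $1$.

Solving $\Psi(Z)=t^{-1}\Delta$ gives $\Delta=g(1+Z')$, with $g\in H'$, $Z'\in\ker\Pi'$ and $\|Z'\|\le P\varepsilon$. For a Galois automorphism $\sigma$ we get $\sigma(g)^{-1}g(1+Z')=1+\sigma Z'$. So $\sigma(g)^{-1}g=\exp Y$ with $Y\in\mathrm{Lie}\,H'$ and $\|Y\|\le P\varepsilon$. Then $\Psi(Y+Z')=\Psi(\sigma Z')$, which forces $Y=0$. Thus $g$ is defined over $\mathbb Q_p$. ∎

**Lemma 9.** Let $H_m\subset H(\mathbb Q_p)$ be the subgroup generated by $m$-th powers. Every coset $xH_m\subset X(\mathbb Q_p)$ contains a point with $\ell\le E(r_p+\log p)$.

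*Proof.* Choose $x$ with minimal $\ell$ in its coset. Put $R=n^{c_0}(r_p+\log p)$ for a sufficiently large constant $c_0$.

*Step 1: the direction of $x$.* Over a finite extension, the Cartan decomposition gives $y^{-1}x=k_1t_1k_2$, where $t_1\in T$ and $k_1,k_2$ are integral points of the split model. The Weyl translates of the big cell cover that model. So each $k_i$ is a product of an integral torus element and $O(n^2)$ elements $\exp(ze_\alpha)$ with $|z|\le1$. Therefore
$$x=ADC,\qquad A=yk_1b,\quad D\in T_0,\quad C=b^{-1}k_2,\qquad\ell(A),\ell(C)\le R.$$
Put $\lambda_i=\log|D_{ii}|$ and $M=\|\lambda\|_\infty$. Then $|\ell(x)-M|\le2R$. We derive a contradiction if $M$ exceeds a sufficiently large constant times $m(4d)^{2n}R$.

Dirichlet's theorem gives an integer $1\le s\le(4d)^n$ and $\nu\in\mathbb Z^n$ with
$$\|\nu-s\lambda/M\|_\infty\le1/(4d).$$
For each $\mu$ in (P4), the integer $\langle\mu,\nu\rangle$ has absolute value at most $1/4$. Hence $\nu\in\Lambda$. Also $\|\nu\|_\infty\le s$, and
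$$\nu_i\ne\nu_j\ \Longrightarrow\ |\lambda_i-\lambda_j|\ge M/(2s).\tag{2}$$

*Step 2: pass to the midpoint.* After reordering, the logarithms of the absolute values of the elementary divisors of $x$ are within $2R$ of the $\lambda_i$. Smith normal form over $\mathbb Q_p$ therefore gives
$$x=kD_1D_2k',\qquad k,k'\in\mathrm{GL}_n(\mathbb Z_p),$$
where $D_1,D_2$ are diagonal over $\mathbb Q_p$ and $\log|(D_j)_{ii}|=\lambda_i/2+O(R)$.

Put $c=D_2k'$ and choose a square root $D^{1/2}\in T_0$. Define
$$J=D_2(k'C^{-1})D^{-1/2}=D_1^{-1}(k^{-1}A)D^{1/2}.$$
The two expressions, and their inverses, give
$$\log|J_{ij}|\le-|\lambda_i-\lambda_j|/2+O(R),\qquad\ell(J)=O(R).\tag{3}$$
The $\mathbb Q_p$-group $H'=cHc^{-1}$ equals $Jb^{-1}HbJ^{-1}$. So the trace-orthogonal projection onto its Lie algebra has norm at most $\exp O(R)$.

*Step 3: shorten $x$.* Choose an integer $\kappa$ with $c_1R\le\kappa\log p\le(c_1+1)R$, where $c_1$ is a large constant. Put $\Delta=\nu(p^\kappa)$ and $t=J\Delta J^{-1}\in H'$. Then $\ell(\Delta)=O(sR)$ and
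$$t^{-1}\Delta-1=t^{-1}(\Delta J-J\Delta)J^{-1}.$$
The $(i,j)$ entry of $\Delta J-J\Delta$ vanishes when $\nu_i=\nu_j$. By (2) and (3),
$$\log\|t^{-1}\Delta-1\|\le-M/(4s)+O(sR).$$
Lemma 8 gives $g\in H'(\mathbb Q_p)$ satisfying the same estimate. By our assumption on $M$, we have $g=\Delta\eta$ with $\log\|\eta-1\|<-2m\ell(\Delta)$. Expanding the power gives $g^m\in\Delta^m\mathrm{GL}_n(\mathbb Z_p)$.

The point $x'=xc^{-1}g^mc=kD_1g^mD_2k'$ lies in $xH_m$. Put $\tau=m\kappa\log p$, so that $\tau s\le M/2$. Then
$$\begin{aligned}\ell(x')&\le\ell(D_1\Delta^m)+\ell(D_2)\\&\le\|\lambda/2-\tau\nu\|_\infty+M/2+O(R)\\&\le M-\tau s+\tau/4+O(R).\end{aligned}$$
The last implied constant does not depend on $c_1$. For large $c_1$ we obtain $\ell(x')<\ell(x)$, a contradiction. ∎

### 4.4 Making the local points compatible

Let $\mathrm N$ denote the norm from $L$ to ℚ on a torus. The group $\rho(G(\mathbb A))$ contains all commutators of $H(\mathbb A)$. Hence
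$$\mathcal N=H(\mathbb Q)\,\rho(G(\mathbb A))\,\mathrm N\,T(\mathbb A_L)$$
is a normal subgroup with abelian quotient.

**Lemma 10.** The group $H(\mathbb A)/\mathcal N$ is killed by $m$. It is generated by the images of $H(\mathbb Q_p)$ for $p\in S'$.

*Proof.* Take a central extension $\widetilde H\to H$ with derived group $G$ and kernel a power of $\mathrm{Res}_{L/\mathbb Q}\mathbb G_m$ [MS, Prop. 3.1]. It is surjective on adelic points. Let $\widetilde T$ be the preimage of $T$, and let $\theta:\widetilde H\to D=\widetilde H/G$ be the quotient map. The tori $\widetilde T$ and $D$ split over $L$. Put
$$\mathcal D=D(\mathbb A)/D(\mathbb Q)\,\mathrm N D(\mathbb A_L).$$

We first show that the kernel of $\widetilde H(\mathbb A)\to\mathcal D$ maps into $\mathcal N$. The map $\widetilde T\to D$ has connected kernel, so it has a section over $L$. After dividing by a norm from $\widetilde T(\mathbb A_L)$, an element $h$ of the kernel thus has $\theta(h)\in D(\mathbb Q)$. Its fibre is a $G$-torsor with an adelic point. By the Hasse principle for simply connected groups, the fibre has a rational point. So $h\in\widetilde H(\mathbb Q)G(\mathbb A)$, as required.

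The group $\mathcal D$ is killed by $m$, which proves the first assertion.

Let $C_L$ be the idele class group. The cohomology sequence and the Tate–Nakayama theorem [Ta] give
$$\mathcal D\hookrightarrow\widehat H^0(\Gamma,X_*(D)\otimes C_L)\cong\widehat H^{-2}(\Gamma,X_*(D)).$$
The image of $D(\mathbb Q_v)$ is the corestriction of $\widehat H^{-2}(\Gamma_v,X_*(D))$. It depends only on the conjugacy class of the decomposition group $\Gamma_v$.

The local images generate $\mathcal D$. Every decomposition group occurs, up to conjugacy, at a prime of $S'$: the noncyclic ones occur in $S$, and the cyclic ones at the primes $p_\sigma$. Finally, $\widetilde H(\mathbb Q_p)\to D(\mathbb Q_p)$ is onto, by Kneser's theorem $H^1(\mathbb Q_p,G)=1$. This proves the second assertion. ∎

**Proposition 11.** There are $x_1\in X(\mathbb Q)$ and $s\in G(\mathbb A)$ such that the adelic point $x_1\rho(s)$ is small.

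*Proof.* For primes $p\notin S'$, use Lemma 7 to choose $a_p\in H(\mathbb Q_p)$ with $\ell_p(x_0a_p)=0$. By Lemma 10, complete this family to an adele $a\in\mathcal N$ with $a_\infty=1$.

Multiplying finitely many components by products of $m$-th powers keeps $a$ in $\mathcal N$. Such products include all of $H(\mathbb R)^\circ$. By Lemma 9 and (P3), we may therefore assume that $x_0a$ is small.

Write $a=h\rho(s)\mathrm N(t)$ with $h\in H(\mathbb Q)$. Write $t=\prod_j\nu_j(z_j)$, where $(\nu_j)$ is the cocharacter basis from (P4) and the $z_j$ are ideles of $L$. By Minkowski's theorem, each $z_j$ factors as $\xi_jz_j'\varrho_j$, where $\xi_j\in L^\times$, $\varrho_j>0$ is embedded diagonally at infinity, and
$$\sum_w\bigl|\log\|z_j'\|_w\bigr|\le\log|\mathrm{disc}\,L|.$$

The $\xi_j$ contribute a rational point to $\mathrm N(t)$, and the $z_j'$ contribute a small adele. The $\varrho_j$ contribute a point in the real identity component of the maximal ℚ-split subtorus of $T$. Such a point is the product of an element of $\rho(G(\mathbb R))$ and an element $z\in A_H(\mathbb R)^\circ$, where $A_H$ is the maximal ℚ-split central torus of $H$. Removing the small factor and changing $s$, we obtain a small adele
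$$x'=x_1\rho(s)z,\qquad x_1\in X(\mathbb Q).$$

It remains to show that $z$ is small. Let $W\subset\mathbb Q^n$ be a weight space of $A_H$, on which $z$ acts by $z_W>0$. The rational character $\chi=\det(\cdot|_W)$ of $H$ is trivial on $\rho(G)$. So
$$\chi(y^{-1}x')=\chi(y^{-1}x_1)\,z_W^{\dim W}.$$
The product formula in $\mathbb Q(y)$ gives $|\log z_W|\le\ell(x')+\sum_vr_v$. Since $b^{-1}zb$ is diagonal with entries $z_W$, the element $z$ is small. ∎

### 4.5 From an adelic point to a rational point

Let $x=x_1\rho(s)$ be small. If $G$ is trivial, we are done. Otherwise give $G(\mathbb A)$ the Tamagawa measure defined by the top form dual to $(Y_i)$. The quotient $[G]=G(\mathbb Q)\backslash G(\mathbb A)$ has volume $1$ [Kt, PR].

**Two sets of controlled volume.** For finite $p$ put $\Omega_p=\rho^{-1}(\mathrm{GL}_n(\mathbb Z_p))\subset G(\mathbb Q_p)$. Put
$$\Omega_\infty=\exp\Bigl\{\sum t_iY_i:|t_i|<\varepsilon\Bigr\},\qquad\Omega=\prod_v\Omega_v.$$
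Choose $\varepsilon$, with $\log(1/\varepsilon)$ small, so that the exponential is injective on this box with Jacobian at least $1/2$, and
$$\|\rho(u'u^{-1})-1\|_\infty<\exp(-2\ell(x))\qquad(u,u'\in\Omega_\infty).\tag{4}$$

For $p\notin S$, Lemma 7 gives a semisimple model $\mathcal G$ of $G$. Our top form generates its invariant top forms, because $\delta$ is a unit. The order formula for finite semisimple groups gives
$$\mathrm{vol}(\Omega_p)\ge|\mathcal G(\mathbb F_p)|\,p^{-\dim G}\ge(1-p^{-2})^n.$$

For $p\in S$, every $m_0$-th power in $H^{\mathrm{der}}(\mathbb Q_p)$ lifts to $G(\mathbb Q_p)$. Thus $\rho(\Omega_p)$ contains $\exp(m_0p^2\sum\mathbb Z_pY_i)$, and $\mathrm{vol}(\Omega_p)\ge|m_0p^2|_p^{\dim G}$. Altogether, $\mathrm{vol}(\Omega)\ge B^{-E}$.

Let $A_1,A_2\subset[G]$ be the images of $s\Omega$ and $\Omega$. Suppose $gsu=su'$ with $g\in G(\mathbb Q)$ and $u,u'\in\Omega$. The rational matrix
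$$x_1\rho(g)x_1^{-1}-1=x\bigl(\rho(u'u^{-1})-1\bigr)x^{-1}$$
has product of local norms less than $1$, by (4). It is therefore zero, and $g\in\ker\rho$. So the map $s\Omega\to A_1$ has fibres of size at most $m_0$. The same argument applies to $A_2$. Both sets have volume at least $B^{-E}$.

**The spectral gap.** Let $q=p_1$, which splits completely in $L$. Then $G$ is split over $\mathbb Q_q$. Put $K=\mathcal G(\mathbb Z_q)$ and $a_j=\eta(q^j)$, where $\eta$ is the sum of the positive coroots. For $K$-invariant $\varphi_1,\varphi_2\in L^2([G])$ of mean zero,
$$|\langle a_j\varphi_1,\varphi_2\rangle|\le(2j+1)q^{-j/2}\,\|\varphi_1\|\,\|\varphi_2\|.\tag{5}$$

This is the standard uniform bound used in [COU]. We recall its sources, to show that its constants do not depend on $G$. Consider a simple factor $\mathrm{Res}_{F/\mathbb Q}G'$ and a place $\mathfrak q$ over $q$. By strong approximation, the mean-zero space has no $G'(F_{\mathfrak q})$-invariant vector.

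- If $G'$ has absolute rank at least two, apply Oh's theorem [Oh, Thm. 1.1] to one simple root. It bounds the normalized coefficient by the Harish-Chandra function of $\mathrm{PGL}_2$ at $\mathrm{diag}(q^{2j},1)$, which is at most $(2j+1)q^{-j}$.
- In absolute rank one, the Jacquet–Langlands correspondence and the Gelbart–Jacquet bound $q^{1/4}$ on Satake parameters [GJ] give $(2j+1)q^{-j/2}$.

The averaging operator for $Ka_jK$ is the tensor product of those of the simple factors. Each has norm at most one and preserves both the constants and the mean-zero space. This gives (5).

**Conclusion.** We have $(2j+1)q^{-j/2}\le5q^{-j/4}$. Choose the least $j$ with
$$5q^{-j/4}<\bigl(\mathrm{vol}(A_1)\,\mathrm{vol}(A_2)\bigr)^{1/2}.$$
Then $j\log q$ is small. The weights of $\rho\circ\eta$ are those of an $n$-dimensional $\mathfrak{sl}_2$-module. So $\ell(\rho(a_j))\le nj\log q$ is small too.

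Apply (5) to the indicator functions of $A_1,A_2$ minus their means. It shows that $A_1a_j$ meets $A_2$. Thus $sua_j=gu'$ for some $u,u'\in\Omega$ and $g\in G(\mathbb Q)$. The rational point
$$x_1\rho(g)=x\,\rho(u\,a_j\,u'^{-1})$$
of $X$ is small. By §4.1, this proves Theorem 2. ∎

## 5. Proof of Theorem 3

Let
$$f_k=k^3x_1^3+\sum_{i=1}^{n-1}x_i^2x_{i+1}.$$
Then $f_k(x)=f_1(Dx)$, where $D=\mathrm{diag}(k,k^{-2},k^4,\dots)$ and $\det D=k^{(1-(-2)^n)/3}$.

We show that the stabilizer of $f_1$ has traceless Lie algebra. Suppose $\sum a_{ij}x_j\partial_if_1=0$. The coefficients of
$$x_1x_3x_4,\quad x_1x_2^2,\quad x_2x_4x_5,\quad x_2x_3^2,\quad x_1^2x_3,\quad x_1x_2x_3,\quad x_1^3$$
show in turn that $a_{31},a_{12},a_{42},a_{23},a_{13},a_{21},a_{11}$ vanish. The coefficient of $x_i^2x_{i+1}$ then gives $a_{i+1,i+1}=-2a_{ii}$. So all diagonal entries vanish.

The determinant therefore has finite image on the stabilizer, and it equals $\pm1$ on rational points. Every rational $A$ with $f_k(x)=f_1(Ax)$ thus has $|\det A|=\det D$. If the entries of $A$ have bit size at most $\beta$, then $\bigl|\log|\det A|\bigr|=O(n^2\beta)$. Hence $\beta=\Omega(2^nn^{-2}\log k)$. The same holds for $A^{-1}$. ∎

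Theorem 3 limits the size of explicit equivalences, not the complexity of the decision problem. Whether $\mathrm{EQ}(\mathbb Q)$ or $\mathrm{EQ}(\mathbb R)$ lies in the polynomial hierarchy is not settled here.

## References

- [ACV] D. Abramovich, A. Corti, A. Vistoli, Twisted bundles and admissible covers, *Comm. Algebra* 31 (2003).
- [AGS] R. Andrews, A. Garg, É. Schost, Hilbert's Nullstellensatz is in the counting hierarchy, arXiv:2602.17904.
- [BR] S. Basu, M.-F. Roy, Bounding the radii of balls meeting every connected component of semi-algebraic sets, *J. Symbolic Comput.* 45 (2010).
- [Be] K. Behrend, The Lefschetz trace formula for algebraic stacks, *Invent. Math.* 112 (1993).
- [BHZ] R. Boppana, J. Håstad, S. Zachos, Does co-NP have short interactive proofs?, *Inform. Process. Lett.* 25 (1987).
- [COU] L. Clozel, H. Oh, E. Ullmo, Hecke operators and equidistribution of Hecke points, *Invent. Math.* 144 (2001).
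- [DM] P. Deligne, D. Mumford, The irreducibility of the space of curves of given genus, *Publ. Math. IHÉS* 36 (1969).
- [DT] N. Dunfield, W. Thurston, Finite covers of random 3-manifolds, *Invent. Math.* 166 (2006).
- [EVW] J. Ellenberg, A. Venkatesh, C. Westerland, Homological stability for Hurwitz spaces and the Cohen–Lenstra conjecture over function fields, *Ann. of Math.* 183 (2016).
- [GJ] S. Gelbart, H. Jacquet, A relation between automorphic representations of GL(2) and GL(3), *Ann. Sci. ÉNS* 11 (1978).
- [GQ] J. Grochow, Y. Qiao, Isomorphism problems for tensors, groups, and cubic forms: completeness and reductions, arXiv:1907.00309.
- [GS] S. Goldwasser, M. Sipser, Private coins versus public coins in interactive proof systems, STOC 1986.
- [Ha] J. Harer, The virtual cohomological dimension of the mapping class group of an orientable surface, *Invent. Math.* 84 (1986).
- [Hu] T. Huffstutler, Integral tensor isomorphism via cubic rings and lattice methods, arXiv:2611.23186.
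- [Ka] E. Kaltofen, Deterministic irreducibility testing of polynomials over large finite fields, *J. Symbolic Comput.* 4 (1987).
- [Ko] P. Koiran, Hilbert's Nullstellensatz is in the polynomial hierarchy, *J. Complexity* 12 (1996).
- [KPS] T. Krick, L. M. Pardo, M. Sombra, Sharp estimates for the arithmetic Nullstellensatz, *Duke Math. J.* 109 (2001).
- [KS] J. Kollár, E. Szabó, Rationally connected varieties over finite fields, *Duke Math. J.* 120 (2003).
- [Kt] R. Kottwitz, Tamagawa numbers, *Ann. of Math.* 127 (1988).
- [LA] G. Lucchini Arteche, Extensions of algebraic groups with finite quotient and nonabelian 2-cohomology, arXiv:1503.06582.
- [LM] H. Li, G. Margulis, Effective estimates on integral quadratic forms: Masser's conjecture, generators of orthogonal groups, and bounds in reduction theory, *GAFA* 26 (2016).
- [LMO] J. Lagarias, H. Montgomery, A. Odlyzko, A bound for the least prime ideal in the Chebotarev density theorem, *Invent. Math.* 54 (1979).
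- [MNS] J. Murthy, V. Nair, C. Saha, Randomized polynomial-time equivalence between determinant and trace-IMM equivalence tests, arXiv, June 2020.
- [MS] J. Milne, K.-y. Shih, Conjugates of Shimura varieties, in *Lecture Notes in Math.* 900 (1982).
- [MST] A. Mohammadi, A. Salehi Golsefidy, F. Thilmany, Diameter of homogeneous spaces: an effective account, arXiv:1811.06253.
- [Oh] H. Oh, Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants, *Duke Math. J.* 113 (2002).
- [PR] V. Platonov, A. Rapinchuk, *Algebraic Groups and Number Theory*, Academic Press, 1994.
- [PY] G. Prasad, J.-K. Yu, On quasi-reductive group schemes, *J. Algebraic Geom.* 15 (2006).
- [Sar] R. A. Sarkisyan, Galois cohomology and some questions of the theory of algorithms, *Math. USSR-Sb.* 39 (1981).
- [Sax] N. Saxena, *Morphisms of Rings and Applications to Complexity*, PhD thesis, IIT Kanpur, 2006.
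- [Ta] J. Tate, The cohomology groups of tori in finite Galois extensions of number fields, *Nagoya Math. J.* 27 (1966).
- [Th] T. Thierauf, The isomorphism problem for read-once branching programs and arithmetic circuits, *Chicago J. Theoret. Comput. Sci.* (1998).
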